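\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem{theorem}{Theorem}
\newtheorem{othertheorem}{Theorem}
\renewcommand{\theothertheorem}{\Alph{othertheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Periodic parameters of marked points in families of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_t$ be a one-parameter algebraic family of plane polynomial
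automorphisms of H\'enon type, defined over $\Qb$. We determine when a
marked point is periodic for infinitely many $t$, and when two marked
points are simultaneously periodic for infinitely many $t$. Unless the
points are identically periodic, the first requires a time-reversing
involution which fixes the point, and the second a symmetry carrying one
point to the other. Both answers follow from a relative Bogomolov theorem
for pairs of families of the same degree.
\end{abstract}

\maketitle

\section{Introduction}

To be periodic, a marked point in a one-parameter family of plane
automorphisms must satisfy two equations in one unknown. We ask when it
can do so infinitely often, and when two marked points can do so
infinitely often together. This is the relative Manin--Mumford problem for
H\'enon maps. Its models are the theorem of Masser and Zannier \cite{MZ}
on elliptic curves and the theorems of Baker and DeMarco \cite{BD} and of
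Favre and Gauthier \cite{FG} on polynomials in one variable.

Both questions were raised by Hsia and Kawaguchi \cite{HK}, who observed
that reversible families can have infinitely many periodic parameters.
Ingram \cite{In} and Y.~Zhang \cite{YZh} bounded the height of these
parameters, and Zhang proved that there are only finitely many under
additional hypotheses, for instance when the family is dissipative. For a
constant family the first question is the dynamical Manin--Mumford
conjecture of Dujardin and Favre \cite{DF}, which Gauthier and Zhang
\cite{GZ} recently proved over $\C$. We do not use their theorem.

We answer both questions for every family over a curve defined over $\Qb$,
with no condition on the Jacobian or on the way the family degenerates.
The two points may even belong to different families of the same degree.
(We do not treat transcendental coefficients, or two families whose
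degrees are multiplicatively independent.)

The method comes from Stankewitz's work on the completely invariant sets
of two polynomials. He compares the two maps in a B\"ottcher coordinate at
their common superattracting point. A germ which respects the level
circles there is a monomial, its coefficient has modulus one, and the
resulting identity of Green's functions propagates out to the Julia sets
(see \cite{St}, Lemmas 6--8). We carry out these steps in parameter space,
at a parameter toward which both marked points escape. Heights take the
place of invariance, and they sharpen ``modulus one'' to ``root of
unity''. The propagated identity confines many algebraic points of bounded
height to a single analytic hypersurface, and an auxiliary polynomial of
Thue--Siegel type then gives an algebraic relation. A separate argument is
needed to show that a common escape parameter exists.

Several other ideas have earlier sources. B\"ottcher coordinates were used
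in parameter space in \cite{BD}, and identities between them were made
algebraic by arithmetic means in \cite{FG} and \cite{Xie}. Small points
were used to compare Green's functions of H\'enon maps in \cite{DF},
\cite{HK} and \cite{YZh}. Lemma~\ref{smooth} is a relative of the results
on smooth Julia sets and bifurcation loci in \cite{BK} and \cite{FG}.

\section{Definitions and basic facts}

We regard $\Qb$ as a subfield of $\C$ and write $h$ for the absolute
logarithmic Weil height, with $h(\infty)=0$. Let $B$ be a smooth
projective curve over $\Qb$ and let $K=\Qb(B)$. The degree of a function
$u\in K$ is its number of poles, counted with multiplicity.

\begin{definition}
A \emph{family of H\'enon type} is a polynomial automorphism $f$ of
$\A^2$, with coefficients in $K$, whose \emph{dynamical degree}
$d=\lim(\deg f^n)^{1/n}$ exceeds $1$. A \emph{marked point} is a point
$P\in K^2$. It is \emph{periodic} if $f^n(P)=P$ in $K^2$ for some $n\ge1$.
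It is \emph{active} if the coordinates of $f^n(P)$, $n\geq0$, have
unbounded degree.
\end{definition}

Thus periodic points, and constant points of constant families, are not
active. Evaluation at a parameter $t$ gives a map $f_t$ and a point
$P(t)$. This fails for finitely many $t$, which we always discard.

\begin{definition}
For a marked point $P$ of $f$ and for $t\in B(\Qb)$ we put
\begin{align*}
\Sigma_f(P)&=\{t: P(t)\text{ is periodic under }f_t\},\\
\hat h_{f,P}(t)&=\limsup_{n\to\infty}d^{-n}h\bigl(f_t^n(P(t))\bigr).
\end{align*}
\end{definition}

The second quantity is Kawaguchi's forward canonical height of $P(t)$ (see
\cite{Ka}). It vanishes on $\Sigma_f(P)$. Conjugating $f$ and moving $P$
accordingly changes it by at most a bounded factor.

\begin{definition}
An automorphism $\sigma$ \emph{reverses} $f^n$ if
$\sigma f^n\sigma^{-1}=f^{-n}$. We let $\RR$ be the group of automorphisms
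over $\Kb$ which commute with or reverse some iterate of $f$, and $\CC$
the subgroup of those which commute with some iterate.
\end{definition}

The next two facts come from the amalgamated product structure of the
group of plane automorphisms. They hold over $\Kb$ as well as over $\C$.

\begin{property}[see \cite{FM}]\label{normal}
The map $f$ is conjugate to a composition of generalized H\'enon maps. In
particular $d$ is an integer, and after a further diagonal change of
coordinates $f$ has the \emph{normal form}
$$f(x,y)=(*,\;y^d+*),\qquad f^{-1}(x,y)=(x^d+*,\;*),$$
where each $*$ is a polynomial of degree less than $d$. Every involution
of the plane is conjugate to a linear one.
\end{property}

Hence a nontrivial involution of Jacobian $1$ has exactly one fixed point,
while an involution of Jacobian $-1$ has a curve of fixed points.

\begin{property}[see \cite{La}]\label{lamy}
The group $\langle f\rangle$ has finite index in $\RR$.
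\end{property}

\begin{example}
Let $f_t(x,y)=(y,y^2+t-x)$ and $P=(0,0)$. The involution
$\sigma(x,y)=(y,x)$ reverses $f$ and fixes $P$. If $f_t^n(P)$ lies on the
diagonal, then $f_t^{-n}(P)=\sigma f_t^n(P)=f_t^n(P)$. So a single
equation in $t$ suffices to make $P$ periodic.
\end{example}

\begin{example}
Let $f_t(x,y)=(y,y^3+ty-x)$, which commutes with $\gamma(x,y)=(-x,-y)$.
For any marked point $P$, the points $P$ and $\gamma f(P)$ have the same
periodic parameters.
\end{example}

The following theorems say that no other mechanisms exist.

\begin{theorem}\label{main}
Let $f$ and $g$ be families of H\'enon type with the same dynamical
degree. Let $P$ be active for $f$ and $Q$ active for $g$. Suppose that
there are distinct parameters $t_1,t_2,\dots$ with
$$\hat h_{f,P}(t_j)+\hat h_{g,Q}(t_j)\to0.$$
Then there are an integer $q\geq1$ and a polynomial automorphism $\sigma$
over $K$ such that
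\begin{equation}\label{concl}
\sigma f^q\sigma^{-1}=g^q\quad\text{and}\quad\sigma(P)=Q.
\end{equation}
\end{theorem}

\begin{theorem}\label{two}
Let $f$ and $g$ be families of H\'enon type with the same dynamical
degree, and let $P$ and $Q$ be non-periodic marked points of $f$ and $g$.
Then $\Sigma_f(P)\cap\Sigma_g(Q)$ is infinite if and only if $\Sigma_f(P)$
is infinite and \eqref{concl} holds for some $q$ and $\sigma$.
\end{theorem}

\begin{theorem}\label{one}
Let $P$ be a non-periodic marked point of a family $f$ of H\'enon type.
Then $\Sigma_f(P)$ is infinite if and only if $P$ is active and some
iterate of $f$ is reversed by involutions $\sigma$ and $\sigma'$ over
$\Kb$, possibly equal, with
$$\sigma(P)=P\quad\text{and}\quad\Jac\sigma'=-1.$$
\end{theorem}

Taking Jacobians in $\sigma f^q\sigma^{-1}=f^{-q}$, we obtain the
following.

\begin{corollary}
If $\Jac f$ is not a constant root of unity, then every non-periodic
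marked point has only finitely many periodic parameters.
\end{corollary}

\section{Auxiliary results}

From now on $f$ is in normal form. This can be arranged after replacing
$B$ by a finite cover. We begin with the usual filtration and B\"ottcher
function (see \cite{BS} and \cite{HO}), keeping track of the constants.

Suppose that $f$ is defined over a field with an absolute value, and write
$\|p\|=\max(|x|,|y|)$ for $p=(x,y)$. Call $R$ \emph{admissible} if it
bounds the coefficients of $f^{\pm1}$. In the archimedean case we require
$R$ to be at least $2^{d+1}d^2$ times such a bound. Put
$$V=\{\|p\|\le R\},\qquad V^+=\{|y|>R,\ |x|\le|y|\},\qquad
G^+(p)=\lim_{n\to\infty} d^{-n}\log^+\|f^n(p)\|.$$

\begin{lemma}\label{filt}
Let $R$ be admissible.
\begin{enumerate}
\item[(i)] The sets $V^+$ and $V\cup V^+$ are forward invariant. On
$V\cup V^+$, both $\log^+|y|$ and $\log^+\|p\|$ are within $2\log R$ of
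$G^+(p)$.
\item[(ii)] In the non-archimedean case, $|y\circ f-y^d|<|y|^d$ and
$G^+=\log|y|$ on $V^+$.
\item[(iii)] Over $\C$ there is a holomorphic function $\varphi$ on
$\{|y|>R,\ |x|<2|y|\}$, depending holomorphically on the coefficients of
$f$, with
$$\varphi\circ f=\varphi^d,\qquad\log|\varphi|=G^+,\qquad|\varphi-y|\le R.$$
Moreover $\partial\varphi/\partial y\ne0$ at the points of $V^+$ where
$|y|\ge R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the non-archimedean case the terms $*$ are at most $R|y|^{d-1}$ on
$V^+$. In the archimedean case they are at most $\frac14R|y|^{d-1}$ on the
larger set in (iii). This gives (ii), the invariance of $V^+$, and the
estimate in (i) on $V^+$. The same computation for $f^{-1}$ shows that
$f^{-1}$ preserves the complement of $V\cup V^+$.

We also have $\max(\|f(p)\|,R)\le c\max(\|p\|,R)^d$, with $c=2$ in the
archimedean case and $c=1$ otherwise. So $G^+\le\log(cR)$ on $V$, which
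completes (i).

For (iii), write $y\circ f=y^d(1+\epsilon)$, so that
$|\epsilon|\le R/(4|y|)$, and set
$\varphi=y\prod_{j\ge0}(1+\epsilon\circ f^j)^{1/d^{j+1}}$. Then
$|\log(\varphi/y)|\le R/(3|y|)$, and hence $|\varphi-y|\le R$. The last
assertion is Cauchy's estimate on the disc of radius $|y|/2$ about $y$.
\end{proof}

\begin{lemma}\label{curves}
Let $A\in\Kb[x,y]$ be non-constant. For all large $m$, the homogeneous
part of top degree of $A\circ f^m$ is a multiple of a power of $y$, and
$\deg(A\circ f^m)\to\infty$. Consequently $f$ has no periodic curves, and
every non-periodic point has a Zariski dense forward orbit under every
iterate of $f$.
\end{lemma}

\begin{proof}
A branch at infinity of $\{A=0\}$ is a point of norm greater than $1$ over
the field $\Kb((z))$, for which $R=1$ is admissible. Its backward orbit
avoids $V$, which is invariant under $f^{\pm1}$. It cannot remain in
$V^+$, by Lemma~\ref{filt}(ii) and the discreteness of the valuation. So
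it eventually stays in $\{|x|>|y|\}$. This proves the first assertion, and
each further composition with $f$ then multiplies the degree by $d$.
\end{proof}

We now apply Lemma~\ref{filt} to a marked point. Write
$f^n(P)=(x_n,y_n)$. Choose a non-constant $\Theta\in K$ whose polar
divisor dominates those of the coefficients of $f^{\pm1}$ and of the
coordinates of $P$. Let $B^\circ$ be the complement of the poles of
$\Theta$. Let $k$ be a totally imaginary number field over which these
data, and each pole of $\Theta$, are defined. In each of the three
settings below, $R$ is chosen so that $P$ lies in $V$. Its forward orbit
then lies in $V\cup V^+$.

First, let $b\in B$, give $K$ the absolute value
$|u|_b=e^{-\operatorname{ord}_bu}$, and take $R=\max(1,|\Theta|_b)$. Put
$\alpha_b=G^+(P)$ and $\alpha=\sum_b\alpha_b$. We have $\alpha_b=0$ for
$b\in B^\circ$. If $\alpha_b>0$, then for large $n$ the function $y_n$ has
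a pole of order exactly $\alpha_bd^n$ at $b$, and $y_{n+1}/y_n^d$ takes
the value $1$ there. Also $\deg y_n=\alpha d^n+O(1)$ and
$\deg x_n=O(d^n)$. Thus $P$ is active exactly when $\alpha>0$.

Second, each of the functions dominated by $\Theta$ satisfies a monic
equation whose $i$th coefficient is a polynomial of degree at most $i$ in
$\Theta$. So at a place $v$ of $k$ we may take
$R=C_v\max(1,|\Theta(t)|_v)$ for $f_t$ and $P(t)$, with $C_v=1$ for almost
all $v$. Summing Lemma~\ref{filt}(i) over the places of $k(t)$ gives
\begin{equation}\label{height}
h\bigl(x_n(t),y_n(t)\bigr)\le d^n\hat h_{f,P}(t)+C\bigl(1+h(\Theta(t))\bigr)
\end{equation}
for $t\in B^\circ(\Qb)$, with $C$ independent of $n$ and $t$.

Third, for $t\in B^\circ(\C)$ we take $R(t)=C_\infty\max(1,|\Theta(t)|)$.
We write $\varphi_t$ and $G_t^+$ for the functions attached to $f_t$, and
put $G(t)=G_t^+(P(t))$. Then
\begin{equation}\label{green}
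\bigl|\,d^nG(t)-\log^+|y_n(t)|\,\bigr|\le2\log R(t).
\end{equation}
So $G$ is continuous and subharmonic, and by Lemma~\ref{filt}(iii) it is
harmonic where it is positive. If $z$ is a local coordinate at $b$, then
\eqref{green} also gives
\begin{equation}\label{growth}
G=(\alpha_b+o(1))\log(1/|z|)\quad\text{as }z\to0.
\end{equation}

\begin{lemma}\label{smooth}
If $P$ is active, there is no harmonic function $H$ on the complement of a
finite subset of $B(\C)$ such that $G=\max(H,0)$.
\end{lemma}

\begin{proof}
Suppose that $H$ exists. It is unbounded by \eqref{growth}. It takes both
signs, since a nonnegative harmonic function on a finitely punctured
compact surface is constant. Hence near some $t_0\in B^\circ(\C)$ there is
a coordinate $\zeta\mapsto t(\zeta)$ with $t(0)=t_0$ and $H=\im\zeta$. Fix
one $R$ which is at least $R(t)$ for all $t$ near $t_0$, and put
$$\ell_n(\zeta)=f_t^n(P(t)),\qquad\text{where }t=t(\zeta/d^n).$$
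Then $G_t^+(\ell_n(\zeta))=\max(\im\zeta,0)$. By Lemma~\ref{filt}(i), a
subsequence converges locally uniformly to an entire map
$\ell:\C\to\C^2$.

For $j\ge0$, the map $\ell^{(j)}=f_{t_0}^{-j}\circ\ell$ is the limit of
$f_t^{n-j}(P(t))$. It therefore takes values in the closed set
$V\cup V^+$, and
$$G_{t_0}^+\circ\ell^{(j)}=d^{-j}\max(\im\zeta,0).$$
On a half-plane $\im\zeta>c$ its values lie in $V^+$. There, comparing
moduli, we find $\varphi_{t_0}\circ\ell^{(j)}=c_je^{-i\zeta/d^j}$ with
$|c_j|=1$. The entire function $y\circ\ell^{(j)}-c_je^{-i\zeta/d^j}$ is
bounded by $R$ on this half-plane, and both of its terms are bounded on
the complement. So it is constant.

It follows that the field $\C(x\circ\ell,y\circ\ell)$ contains the union
of the strictly increasing fields $\C(e^{-i\zeta/d^j})$. This is
impossible, since a subextension of a finitely generated field extension
is finitely generated.
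\end{proof}

The next lemma supplies the auxiliary polynomial.

\begin{lemma}\label{aux}
Let $X$ be a compact subset of a complex manifold of dimension $4$, let
$\Psi$ be a holomorphic map from that manifold to $\C^5$, and let
$\Lambda>0$. For all large $D$ there is a nonzero polynomial $F$ in five
variables, of degree at most $D$ in each and with integer coefficients of
modulus at most $e^D$, such that $|F\circ\Psi|\le e^{-\Lambda D}$ on $X$.
\end{lemma}

\begin{proof}
Choose finitely many charts, each defined near the closed unit polydisc,
whose polydiscs of radius $1/2$ cover $X$. There are at least $e^{D^6}$
polynomials of the given degrees with integer coefficients in $[0,e^D]$.
For each of them, $F\circ\Psi$ is bounded by $e^{CD}$ in every chart, and
hence so are its Taylor coefficients.

Let $T=\Lambda'D$, with $\Lambda'$ a fixed integer. Record, to within
$e^{-T}$, the $T^4$ coefficients in each chart all of whose indices are
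less than $T$. There are only $\exp(O(D^5))$ possible records, so two of
the polynomials have the same one. Their difference $F$ satisfies
$|F\circ\Psi|=O(e^{-T}+e^{CD}2^{-T})$ on $X$. It remains to take
$\Lambda'$ large.
\end{proof}

\begin{lemma}\label{graph}
Let $f$ and $g$ be of H\'enon type, and let $P$ and $Q$ be non-periodic
for $f$ and $g$. If the points $(f^n(P),g^n(Q))$, $n\ge0$, are not Zariski
dense in $\A^4$ over $\Kb$, then \eqref{concl} holds for some $q$ and some
automorphism $\sigma$ over $\Kb$.
\end{lemma}

\begin{proof}
The automorphism $\Phi=(f,g)$ maps the closure of these points into
itself, hence onto itself by the descending chain condition. Let $Y$ be an
irreducible component of the closure which contains $(P,Q)$, and choose
$q$ with $\Phi^q(Y)=Y$. By Lemma~\ref{curves}, both projections
$\pi_1,\pi_2:Y\to\A^2$ are dominant. So $\dim Y$ is $2$ or $3$.

Suppose that $\dim Y=3$. Then $Y=\{F=0\}$ with $F\circ\Phi^q=cF$. The
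polynomials $F(\cdot,p')$, $p'\in\Kb^2$, span a finite-dimensional space
which is stable under composition with $f^q$. By Lemma~\ref{curves} they
are all constant. So $F$ depends only on $p'$, contrary to the dominance
of $\pi_2$.

Thus $\dim Y=2$. Let $U$ be the largest open set over which $\pi_1$ is
finite and \'etale. It is nonempty and invariant under $f^q$, so its
complement is finite by Lemma~\ref{curves}. Hence $U$ is simply connected,
and $\pi_1$ is an isomorphism over $U$. The map $\sigma=\pi_2\pi_1^{-1}$
extends across the finite set to a polynomial map, whose graph is $Y$. By
symmetry $\sigma$ has a polynomial inverse. The invariance of $Y$ gives
\eqref{concl}.
\end{proof}

Finally we recall some arithmetic intersection theory. For $u\in k(B)$,
let $L_u$ be the pullback by $u$ of $\mathcal O(1)$ with its standard
adelic metric. It is semipositive, its degree is $\deg u$, its height
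function is $h\circ u$, and $L_u^2=0$. Its curvature $\mu_{u,v}$ at a
place $v$ is a positive measure of mass $\deg u$, equal to
$dd^c\log^+|u|$ on the finite part at a complex place. We normalize
intersection numbers to be independent of $k$, with local weights $n_v$.

\begin{othertheorem}\label{arakelov}
On the curve $B$ the following hold.
\begin{enumerate}
\item[(a)] \textup{(\cite{Zh}, Theorem 1.10)} If $L$ is semipositive of
positive degree, and infinitely many points have $L$-height at most $c$,
then $L^2\le2c\deg L$.
\item[(b)] \textup{(see \cite{CT})} For a nonzero section $s$ of $L_w$,
$$L_u\cdot L_w=\sum_{t\in\operatorname{div}s}h(u(t))
-\sum_vn_v\int\log\|s\|_v\,d\mu_{u,v}.$$
\item[(c)] \textup{(Faltings and Hriljac; see \cite{YZ})} The intersection
form is negative semidefinite on integrable adelic line bundles of degree
zero.
\end{enumerate}
\end{othertheorem}

\section{Proof of the main results}

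We assume the hypotheses of Theorem~\ref{main} until its proof is
complete. We put both $f$ and $g$ in normal form and choose $\Theta$, $k$
and $R(t)$ to serve for both. A tilde marks the objects attached to $g$
and $Q$.

Call a sequence $(u_n)$ in $k(B)$ \emph{moderate} if there is a constant
$C$ such that, for all large $n$,
$$\deg u_n\le Cd^n\quad\text{and}\quad\limsup_{j\to\infty}h(u_n(t_j))\le C.$$
Sums, products and quotients of moderate sequences are moderate.

\begin{lemma}\label{moderate}
Constant sequences are moderate, and so are $(x_n)$, $(y_n)$,
$(\tilde x_n)$ and $(\tilde y_n)$.
\end{lemma}

\begin{proof}
For fixed $u$, the ratio $h(u(t))/h(\Theta(t))$ tends to
$\deg u/\deg\Theta$ as $h(\Theta(t))\to\infty$ (see \cite{HS}, Part B).
Apply this to $u=y_n$, with $n$ so large that $\deg y_n/\deg\Theta$
exceeds the constant in \eqref{height}. We find that $h(\Theta(t_j))$ is
bounded. The lemma now follows from \eqref{height}.
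\end{proof}

\begin{lemma}\label{fibre}
Let $(u_n)$ and $(w_n)$ be moderate, with $w_n$ non-constant. There is a
constant $C$ such that, for large $n$ and all $\xi\in\Qb\cup\{\infty\}$,
$$L_{u_n}\cdot L_{w_n}\le Cd^n\quad\text{and}\quad
\sum_{w_n(t)=\xi}h(u_n(t))\le C(1+h(\xi))d^n,$$
where the points are counted with multiplicity.
\end{lemma}

\begin{proof}
The first bound is Theorem~\ref{arakelov}(a) for $L_{u_n}+L_{w_n}$. For
the second, apply Theorem~\ref{arakelov}(b) to the section $w_n-\xi$. Its
norm at $v$ is at most $\max(1,|\xi|_v)$, or twice this if $v$ is
archimedean. For $\xi=\infty$ use the section $1$, whose norm is at most
$1$.
\end{proof}

We shall combine Lemma~\ref{fibre} with a direct consequence of the
definition of $h$. If $u\in k(B)$, and $Z$ is a finite set of points with
multiplicities which is stable under $\operatorname{Gal}(\Qb/k)$, then
\begin{equation}\label{liouville}
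\sum_{t\in Z,\ u(t)\neq\infty}\log^+|u(t)|\le[k:\Q]\sum_{t\in Z}h(u(t)).
\end{equation}

The first step is to show that $G$ and $\tilde G$ have the same level
curves wherever both are positive.

\begin{lemma}\label{ratio}
The ratio $\tilde G/G$ is constant on each component of $\{G>0\}$.
\end{lemma}

\begin{proof}
By continuity it is enough to show that the ratio is constant on a small
disc $U$ on whose closure both functions are positive. Suppose that it is
not. Then there are positive integers $r,s$ such that $rG-s\tilde G$
changes sign on $U$. Put $w_n=y_n^r/\tilde y_n^s$. For large $n$, both
$f_t^n(P(t))$ and $g_t^n(Q(t))$ lie in $V^+$ for all $t\in U$. So
Lemma~\ref{filt}(iii) gives, uniformly on $U$,
$$w_n=\exp\bigl(d^n\eta+o(1)\bigr),$$
where $\eta$ is holomorphic, independent of $n$, and has real part
$rG-s\tilde G$.

Near some point where its real part vanishes, $\eta$ is a coordinate. By
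Rouch\'e's theorem, the equation $w_n=1$ then has at least $cd^n$
solutions in $U$, for some $c>0$. By \eqref{green} we may assume that
$\log|y_n|\ge cd^n$ at each of them. Now \eqref{liouville} gives
$$\sum_{w_n(t)=1}h(y_n(t))\ge c^2d^{2n}/[k:\Q],$$
which contradicts Lemma~\ref{fibre}.
\end{proof}

The two points might escape toward different degenerate parameters, and
then there would be no place at which to compare B\"ottcher functions. The
next lemma rules this out.

\begin{lemma}\label{common}
There is a point $b\in B$ with $\alpha_b>0$ and $\tilde\alpha_b>0$.
\end{lemma}

\begin{proof}
Every component $W$ of $\{G>0\}$ contains a punctured neighborhood of some
$b$ with $\alpha_b>0$. Otherwise, by \eqref{growth}, the function equal to
$G$ on $W$ and to $0$ elsewhere would extend subharmonically to $B(\C)$.
It would then be constant, and hence zero. If $\tilde G$ is positive
somewhere in $W$, then Lemma~\ref{ratio} and \eqref{growth} give
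$\tilde\alpha_b>0$, and we are done.

So suppose that $\min(G,\tilde G)=0$ everywhere. Then
$G=\alpha\max(H,0)$, where $H=G/\alpha-\tilde G/\tilde\alpha$. We show
that $H$ is harmonic on $B^\circ(\C)$, in contradiction with
Lemma~\ref{smooth}. The adelic $\Q$-line bundle
$$M_n=\frac{L_{y_n}}{\deg y_n}-\frac{L_{\tilde y_n}}{\deg\tilde y_n}$$
has degree zero, and $M_n^2\ge-Cd^{-n}$ by Lemma~\ref{fibre}. Let $\chi$
be a smooth real function with compact support in $B^\circ(\C)$. Let
$N$ be the trivial bundle with the metric $e^{-\chi}$ at our complex place
and the trivial metric elsewhere. By Theorem~\ref{arakelov}(c) and the
Cauchy--Schwarz inequality,
$$(M_n\cdot N)^2\le M_n^2\,N^2\longrightarrow0.$$
But $M_n\cdot N$ is a fixed positive multiple of
$$\int\left(\frac{\log^+|y_n|}{\deg y_n}
-\frac{\log^+|\tilde y_n|}{\deg\tilde y_n}\right)dd^c\chi,$$
which tends to $\int H\,dd^c\chi$ by \eqref{green}. So this last integral
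vanishes for every $\chi$.
\end{proof}

Fix such a point $b$. We now obtain the monomial relation and propagate
it.

\begin{lemma}\label{monomial}
There are positive integers $r,s,\rho$ and a non-constant function
$\theta\in k(B)$, regular outside $b$, with the following property. For
large $n$, let $w_n=\theta y_n$, and let $\Omega_n$ be the component of
$\{|w_n|>\rho\}\subset B(\C)$ which contains $b$. Then at each
$t\in\Omega_n\cap B^\circ(\C)$ we have $|y_n|,|\tilde y_n|\ge R(t)^2$ and
\begin{equation}\label{relation}
\varphi_t(x_n,y_n)^r=\tilde\varphi_t(\tilde x_n,\tilde y_n)^s.
\end{equation}
\end{lemma}

\begin{proof}
The numbers $\alpha_b$ and $\tilde\alpha_b$ are rational. Choose $r,s$
with $r\alpha_b=s\tilde\alpha_b$. For large $n$, the function
$u_n=y_n^r/\tilde y_n^s$ has a finite nonzero value $\lambda_n$ at $b$,
and $\lambda_{n+1}=\lambda_n^d$. Lemma~\ref{fibre}, applied to $(u_n)$ and
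the poles of $y_n$, gives $\alpha_bd^nh(\lambda_n)\le Cd^n$. Since
$h(\lambda_{n+1})=d\,h(\lambda_n)$, these heights vanish. So the
$\lambda_n$ are roots of unity of bounded order. Multiplying $r$ and $s$
by a common integer, we arrange that $\lambda_n=1$.

Let $W$ be the component of $\{G>0\}$ which contains a punctured
neighborhood of $b$. By Lemma~\ref{ratio} and \eqref{growth},
$rG=s\tilde G$ on $W$. Choose an integer $E\geq3$ with $(E-2)r/s\ge4$. By
\eqref{green},
\begin{equation}\label{large}
t\in W\ \text{ and }\ |y_n(t)|>R(t)^E\quad\Longrightarrow\quad
|\tilde y_n(t)|\ge R(t)^2.
\end{equation}

By the Riemann--Roch theorem there is a non-constant $\theta$ such that
$\theta$ and $\theta\Theta^E$ are regular outside $b$. Let $U$ be a disc
about $b$, so small that $G\ge c\log R(t)$ on $U\setminus\{b\}$ for some
$c>0$. For large $n$, \eqref{green} gives $|y_n|>R(t)^E$ on
$U\setminus\{b\}$. Outside $U$ we have $|\theta|R(t)^E\le\rho$ for some
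integer $\rho$. Therefore $|y_n|>R(t)^E$ throughout the connected set
$\Omega_n\cap B^\circ(\C)$. It follows that this set lies in $W$, and
\eqref{large} applies.

Both sides of \eqref{relation} are thus holomorphic on
$\Omega_n\cap B^\circ(\C)$. Their quotient has modulus
$\exp(d^n(rG-s\tilde G))=1$, so it is constant. As $t\to b$ we have
$R(t)\to\infty$, so $\varphi_t/y_n$ and $\tilde\varphi_t/\tilde y_n$ tend
to $1$ by Lemma~\ref{filt}(iii). The constant is therefore $\lambda_n=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We keep the notation of Lemma~\ref{monomial}. The sequence $(w_n)$ is
moderate. For $m\ge1$, let $Z=Z_{n,m}$ be the set of solutions, counted
with multiplicity, of
$$w_n(t)=2\rho\,\omega,\qquad\omega\text{ a primitive $m$th root of unity}.$$
It is stable under $\operatorname{Gal}(\Qb/k)$. For fixed $n$ these sets
are pairwise disjoint, so all but finitely many of them avoid any given
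finite set. We consider only those which lie in $B^\circ$. The constants
$c_1,C_1,C_2$ below are independent of $m$ and of the large integer $n$.

The map $w_n$ is proper from $\Omega_n$ to the disc $\{|w|>\rho\}$ about
$\infty$, and its pole at $b$ shows that its degree there is at least
$\alpha_bd^n$. Hence a fraction at least $2c_1>0$ of $Z$ lies in
$\Omega_n$. Since $h(2\rho\omega)=\log2\rho$, Lemma~\ref{fibre} shows that
the average over $Z$ of
$$S(t)=h(\Theta(t))+h(x_n(t))+h(y_n(t))+h(\tilde x_n(t))+h(\tilde y_n(t))$$
is at most $C_1$. By \eqref{liouville} we can then choose $C_2$ so that
these five functions have modulus at most $C_2$ outside a fraction $c_1$
of $Z$.

Let $X$ be the set of $(t,x,y,\tilde x,\tilde y)\in B^\circ(\C)\times\C^4$
such that
\begin{gather*}
|\Theta(t)|\le C_2,\qquad\max(|x|,R(t)^2)\le|y|\le C_2,\qquad
\max(|\tilde x|,R(t)^2)\le|\tilde y|\le C_2,\\
\varphi_t(x,y)^r=\tilde\varphi_t(\tilde x,\tilde y)^s.
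\end{gather*}
It is compact. By Lemma~\ref{filt}(iii) it lies in a smooth analytic
hypersurface, which has dimension $4$. By Lemma~\ref{monomial}, the point
$(t,x_n(t),y_n(t),\tilde x_n(t),\tilde y_n(t))$ belongs to $X$ for a
fraction at least $c_1$ of the points $t\in Z$.

Fix $\Lambda>[k:\Q](C_1+6)/c_1$, and let $F$ and $D$ be given by
Lemma~\ref{aux} for $\Psi=(\Theta(t),x,y,\tilde x,\tilde y)$. We claim
that, for every large $n$, the function
$$u=F(\Theta,x_n,y_n,\tilde x_n,\tilde y_n)\in k(B)$$
is zero. If it is not, choose $m$ so that $Z$ avoids its zeros. We have
$$h(1/u(t))=h(u(t))\le D\,S(t)+D+5\log(D+1)\le D(S(t)+6).$$
On the other hand $\log^+|1/u|\ge\Lambda D$ on a fraction $c_1$ of $Z$.
So \eqref{liouville}, applied to $1/u$, gives
$c_1\Lambda D\le[k:\Q](C_1+6)D$. This contradicts the choice of $\Lambda$
and proves the claim.

Since $\Theta$ is non-constant, $F(\Theta,\cdot)$ is a nonzero polynomial
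in four variables over $K$. It vanishes at $(f^n(P),g^n(Q))$ for all large
$n$, so Lemma~\ref{graph} gives \eqref{concl}. Finally, return to the
original curve and coordinates. The map $\sigma$ is determined by the
equations $\sigma(f^{qn}(P))=g^{qn}(Q)$, $n\geq 0$, which prescribe
$K$-rational values on a Zariski dense set of $K$-rational points. So
$\sigma$ is defined over $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
Sufficiency is clear. For necessity, Theorem~\ref{main} applies once we
show that a non-periodic point with infinitely many periodic parameters is
active. Suppose that the coordinates of all the $f^n(P)$ have degree at
most $N$. Choose $2N+1$ points of $\Sigma_f(P)$, and let $n$ be a common
period. The coordinates of $f^n(P)-P$ have degree at most $2N$ and vanish
at these points. So $f^n(P)=P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
By Property~\ref{lamy} the group $\RR$ is finitely generated. After
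passing to a finite cover and shrinking $B^\circ$, all its elements are
defined over $K$ and specialize at every point of $B^\circ$. There is an
iterate $f^q$ which each element of $\RR$ commutes with or reverses. As
$f^q$ is central in $\CC$, the elements of finite order in $\CC$ form a
finite normal subgroup $\mathcal T$, and $\CC/\mathcal T\cong\Z$. By
Lemma~\ref{curves},
\begin{equation}\label{free}
\text{no nontrivial element of $\CC$ fixes a non-periodic point of $\Kb^2$.}
\end{equation}

\emph{Necessity.} Suppose that $\Sigma_f(P)$ is infinite. We have just
seen that $P$ is active. Theorem~\ref{two}, with $g=f^{-1}$ and $Q=P$,
gives $\sigma\in\RR\setminus\CC$ with $\sigma(P)=P$. By \eqref{free},
$\sigma^2$ is the identity.

Assume, for a contradiction, that every involution in $\RR\setminus\CC$
has Jacobian $1$. Each of them then has a unique fixed point, and so does
each of its specializations. Since $f^{qj}\tau f^{-qj}=f^{2qj}\tau$ for
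$\tau\in\RR\setminus\CC$, these involutions are the conjugates, by powers
of $f$, of finitely many involutions $\tau_i$. Let $P_i$ be the fixed
point of $\tau_i$.

By \eqref{free}, for all but finitely many $t\in\Sigma_f(P)$ no nontrivial
element of $\mathcal T$ fixes $P(t)$. For such $t$, the stabilizer of
$P(t)$ in $\CC$ is infinite cyclic, say with generator $\delta$. It is
normalized by $\sigma$, and $\sigma$ inverts the powers of $f^q$ in it, so
$\sigma\delta\sigma=\delta^{-1}$. Thus $\delta\sigma$ is an involution
fixing $P(t)$. Writing $\delta\sigma=f^j\tau_if^{-j}$, we get
\begin{equation}\label{collide}
P(t)=f_t^j(P_i(t)).
\end{equation}

Some index $i$ occurs for infinitely many $t$. The point $P_i$ is not
periodic, since otherwise \eqref{collide} would force $P$ into its finite
orbit. By \eqref{collide} and Theorem~\ref{two}, $P_i=\gamma(P)$ for some
$\gamma\in\CC$. Take one of these $t$, with its $j$ and $\delta$. By
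\eqref{collide}, $f^j\gamma$ fixes $P(t)$, so $f^j\gamma=\delta^m$ for
some $m\in\Z$. The involutions $\delta\sigma$ and
$\delta^m\sigma\delta^{-m}=\delta^{2m}\sigma$ both fix the non-periodic
point $f^j(P_i)=\delta^m(P)$. By \eqref{free} they are equal, and so
$2m=1$. This contradiction shows that $\sigma'$ exists.

\emph{Sufficiency.} Let $\{A=0\}$ be the curve fixed by $\sigma'$.
Replacing $\sigma'$ by a conjugate under a power of $f^q$, we may assume
by Lemma~\ref{curves} that $A$ is $y^e$ plus terms of lower degree. Shrink
$B^\circ$ so that $A$ specializes and $\sigma'_t$ fixes $\{A_t=0\}$
pointwise. Put $u_n=A(f^{qn}(P))$.

If $u_n(t)=0$, then $P(t)$ is fixed by $\sigma$ and by
$f^{-qn}\sigma'f^{qn}=\sigma'f^{2qn}$, and hence by
$\sigma\sigma'f^{2qn}\in\CC$. For large $n$ this element has infinite
order, so one of its powers is an iterate of $f$. Therefore
$t\in\Sigma_f(P)$.

Suppose that $\Sigma_f(P)$ is finite, and remove it from $B^\circ$. For
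large $n$ the functions $H_n=(ed^{qn})^{-1}\log|u_n|$ are then harmonic on
$B^\circ(\C)$. By Lemma~\ref{filt}, $H_n\le G+o(1)$ locally uniformly, and
$H_n\to G$ on the nonempty set $\{G>0\}$. By Harnack's theorem a
subsequence converges to a harmonic function $H\le G$ which equals $G$
wherever $G>0$. Hence $G=\max(H,0)$, contrary to Lemma~\ref{smooth}.
\end{proof}

\end{document}
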